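\documentclass[11pt,letterpaper]{amsart}
\usepackage[left=1.3in,top=1.2in,right=1.3in,bottom=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\SU}{\mathrm{SU}(2)}
\newcommand{\gtop}{g_4^{\mathrm{top}}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{The smooth slice genus of a link is not computable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm computes the least total genus of disjoint smooth surfaces in the $4$-ball bounded by the components of a link, even up to a bounded error. We also find links whose slice genus drops by an arbitrarily large amount when the $4$-ball is replaced by a homology ball. The obstruction combines linking numbers in covering spaces with $\SU$ representations.
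\end{abstract}

\maketitle

\section{Introduction}

The Seifert genus of a knot can be computed from a diagram \cite{HLP}. Much less is known about surfaces in the $4$-ball. In \cite[Theorem 2]{dMRST}, de Mesmay, Rieck, Sedgwick, and Tancer proved several hardness results, including the following.

\begin{theorem*}
Given a link diagram and an integer $k$, it is NP-hard to decide whether the link has a smoothly slice sublink with $k$ components.
\end{theorem*}

They point out that none of their $4$-dimensional problems was known to be decidable. For the sliceness of knots this is a well known question; see \cite{Manolescu}. Some related questions have recently been answered. The vanishing of all Milnor invariants of a link is decidable \cite{IIKM}, while recognition of $S^4$ up to homeomorphism is not \cite{TwoRelator}. The latter result sharpens Markov's theorem \cite{Markov}. In results of Markov's type, the input is a $4$-manifold with a complicated fundamental group. Our input is a classical link, and our $4$-manifold is the standard ball.

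Let $L=L_1\cup\dots\cup L_\mu$ be a link with vanishing pairwise linking numbers. Its \emph{slice genus} $g_4(L)$, also called its strong slice genus, is the minimum of $\sum g(\Sigma_i)$ over all disjoint, connected, oriented, smoothly and properly embedded compact surfaces $\Sigma_i\subseteq B^4$ with $\partial\Sigma_i=L_i$. It is a concordance invariant, and it vanishes exactly when $L$ is smoothly slice. Locally flat surfaces define $\gtop(L)\le g_4(L)$.

\begin{theorem}\label{thm:uncomputable}
No algorithm computes $g_4(L)$ from a diagram of $L$. Moreover, for any fixed $e$, no algorithm always returns an integer within $e$ of $g_4(L)$.
\end{theorem}

Smooth surfaces in $B^4$ can be enumerated by their movies. It follows that no effectively enumerated family of computable lower bounds, whatever its origin, determines the slice genus of every link.

The main difficulty is specific to the smooth category. Group theory readily produces curves which are null-homotopic for reasons that cannot be predicted algorithmically. In the topological category, null-homotopies can be turned into slice surfaces for suitable satellites \cite{CFT}. There is no such tool for smooth surfaces, and a null-homotopy may have an uncontrolled number of double points. We avoid this by building surfaces which are embedded from the start, but which lie in a family of homology balls. The undecidable question is whether the family contains $B^4$. This requires an obstruction that distinguishes $B^4$ from other homology balls.

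\begin{theorem}\label{thm:homologyball}
For every $d\geq 0$ there is a link $L\subseteq S^3$ whose components bound disjoint smooth oriented surfaces of total genus less than $\gtop(L)-d$ in a smooth integral homology ball.
\end{theorem}

Both theorems follow from a more precise statement.

\begin{theorem}\label{thm:main}
There is an algorithm which takes a finite system $\mathcal S$ of polynomial equations with integer coefficients and an integer $d\ge0$, and returns a link $L$ and an integer $g$ with the following properties.
\begin{enumerate}
\item The components of $L$ bound disjoint smooth oriented surfaces of total genus $g$ in a smooth integral homology ball.
\item If $\mathcal S$ has an integer solution, then $g_4(L)\le g$.
\item If $\mathcal S$ has no integer solution, then $\gtop(L)>g+d$.
\end{enumerate}
\end{theorem}

Our starting point is the method of Davis and Park \cite{DP}, who study a link by lifting its other components to a cover of the exterior of a slice component; see also \cite{CO}. We lift to covers of the exterior of a trivial sublink. The linking numbers of the lifts force a prescribed system of equations to have a solution in a quotient of the fundamental group of a slice disk exterior. The relation between link concordance and equations over groups goes back to Levine \cite{Levine89}, and the version suited to homology cobordisms is developed in \cite{Cha}. We then use a variant of the Gerstenhaber--Rothaus theorem \cite{GR} to show that the meridians cannot normally generate the group. Section~\ref{sect:tool} contains these obstructions. Section~\ref{sect:proof} contains the construction of the links and the proofs of the theorems.

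Theorem~\ref{thm:homologyball} may be compared with the question in \cite{DP} of whether links in homology spheres differ, up to concordance, from links in $S^3$. Here the link stays in $S^3$ and the $4$-manifold varies. In our examples both $g$ and the number of components grow with $\mathcal S$. We do not settle the computability of the smooth slice genus of knots, or of the variant for links that uses one connected surface. Nor do we settle the decidability of sliceness.

\section{Obstruction: Linking numbers and representations}\label{sect:tool}

Surfaces in this section are locally flat. They have normal bundles by \cite[Section 9.3]{FQ}. Let $U$ be an $n$-component unlink with exterior $E(U)$, and let $F=\pi_1(E(U))$, the free group on a set of meridians. Let $\Delta\subseteq B^4$ be any collection of slice disks for $U$, with exterior $E(\Delta)$, and put $\pi=\pi_1(E(\Delta))$.

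By Alexander duality, the meridians define a homology equivalence $\bigvee^n S^1\to E(\Delta)$. Stallings' theorem \cite{Stallings} therefore gives isomorphisms $F/\gamma_kF\cong\pi/\gamma_k\pi$ of lower central quotients. Hence the pro-$2$ completion $\widehat\pi$ is the free pro-$2$ group on the meridians. Free nilpotent groups are residually finite $2$-groups \cite{Gruenberg}, so the image of $\pi$ in $\widehat\pi$ is
\[
\Gamma(\Delta)=\pi\Big/\bigcap_k\gamma_k\pi .
\]
We write $[v]$ for the class of $v\in\widehat\pi$ in the vector space $\HH=H_1(E(\Delta);\Q_2)$.

A closed subgroup of a free pro-$2$ group is free pro-$2$, and its second continuous cohomology with $\F_2$ coefficients vanishes \cite[Section I.4.2]{Serre}. Finitely generated profinite groups are Hopfian. Two consequences will be useful.
\begin{itemize}
\item[(F1)] Elements of $\widehat\pi$ with linearly independent classes form a free basis of the closed subgroup that they generate.
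\item[(F2)] A closed abelian subgroup of $\widehat\pi$ is procyclic. If it contains an element with nonzero class, then it injects into $\HH$.
\end{itemize}

Let $A$ and $A'$ be disjoint oriented knots which are null-homotopic in $E(U)$. Choose paths joining them to the base point. These determine lifts $\widetilde A$ and $\widetilde A'$ to the universal cover of $E(U)$, and we set
\[
\lambda(A,A')=\sum_{f\in F}\lk(\widetilde A,f\widetilde A')\,f\ \in\ \Z[F].
\]
If $A$ bounds a connected oriented surface $\Sigma_A\subseteq E(\Delta)$, let $H_A\le\pi$ be the image of $\pi_1(\Sigma_A)$, based using the same path. Let $\overline H_A$ be the closure of its image in $\widehat\pi$.

\begin{proposition}\label{prop:linking}
Suppose that $A$ and $A'$ bound disjoint surfaces $\Sigma_A,\Sigma_{A'}\subseteq E(\Delta)$.
\begin{enumerate}
\item The group $\overline H_A$ is topologically generated by at most $g(\Sigma_A)$ elements.
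\item If $\lambda(A,A')=\pm(\alpha-\beta)$ with $\alpha,\beta\in F$, then
\[
\beta\in\overline H_A\,\alpha\,\overline H_{A'}
\qquad\text{and}\qquad
\beta\in H_A\,\alpha\,H_{A'}\,[\pi,\pi].
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Since $A$ is null-homotopic, $\pi_1(\Sigma_A)\to\pi$ factors through the group of the closed surface $\Sigma$ obtained by capping off $\Sigma_A$. The induced map $H^1(\overline H_A;\F_2)\to H^1(\Sigma;\F_2)$ is injective. Its image is isotropic for the cup product because $H^2(\overline H_A;\F_2)=0$. Thus $\dim H^1(\overline H_A;\F_2)\le g(\Sigma)$, which proves (1).

For (2), let $\pi\to Q$ be an epimorphism onto a finite $\ell$-group, where $\ell$ is any prime, and let $E_Q$ be the corresponding cover of $E(\Delta)$. We first use a standard argument; compare \cite{Levine94}. The chain complex of $(E(\Delta),\bigvee S^1)$ over $\F_\ell[Q]$ is free, and it becomes acyclic modulo the augmentation ideal. This ideal is nilpotent, so the complex is acyclic. It follows that $H_2(E_Q;\F_\ell)=0$, and hence $H_2(E_Q;\Q)=0$.

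Let $H$ and $H'$ be the images of $H_A$ and $H_{A'}$ in $Q$, and let $A_Q$ and $A'_Q$ be the chosen lifts of the knots. For each $q\in Q$, the cycles $\sum_{h\in H}hA_Q$ and $\sum_{h'\in H'}qh'A'_Q$ bound components of the preimages of $\Sigma_A$ and $\Sigma_{A'}$. These components are disjoint. Both cycles are null-homologous in the cover of $E(U)$, and $H_2(E_Q;\Q)=0$, so their linking number is zero. If $\sum c(q)q$ is the image of $\lambda(A,A')$ in $\Z[Q]$, this says that
\[
\sum_{h\in H,\ h'\in H'}c(h^{-1}qh')=0 .
\]
The left side is a positive multiple of the sum of $c$ over $HqH'$. Therefore $\alpha$ and $\beta$ map into the same double coset.

Letting $Q$ range over the finite $2$-group quotients gives the first assertion of (2), since $\overline H_A\alpha\overline H_{A'}$ is compact. Letting $Q$ range over $H_1(\pi)\otimes\Z/\ell^k$ for all $\ell$ and $k$ gives the second.
\end{proof}

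Gerstenhaber and Rothaus \cite{GR} used a degree argument to solve nonsingular systems of equations in compact connected Lie groups. The group $\Gamma(\Delta)$ may be presented with too many relations for their theorem to apply directly, so we use a mod $2$ degree on part of its representation variety. We identify $\SU$ with the unit quaternions.

\begin{proposition}\label{prop:extension}
Suppose that the classes of $a_1,\dots,a_n\in\Gamma(\Delta)$ form a basis of $H_1(E(\Delta);\Z)$. Then every assignment of elements of $\SU$ to $a_1,\dots,a_n$ extends to a homomorphism $\Gamma(\Delta)\to\SU$.
\end{proposition}

\begin{proof}
Write $\Gamma=\Gamma(\Delta)$ and $G=\SU$. Extend the $a_i$ to a generating set by adding $c_1,\dots,c_s$. Since the $a_i$ generate the abelianization, $\Gamma$ has relations $c_j=w_j(a,c)$ in which every $c_i$ has exponent sum zero in $w_j$. Let $\Pi=\langle a,c\mid c_j=w_j\rangle$. The free nilpotent group of class $k-1$ on the $a_i$ surjects onto $\Pi/\gamma_k\Pi$. The composite to $\Gamma/\gamma_k\Gamma$ is a surjection between isomorphic finitely generated nilpotent groups, and so is an isomorphism. Thus the kernel of $\Pi\to\Gamma$ lies in $\bigcap_k\gamma_k\Pi$.

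By the implicit function theorem, the equations $c_j=w_j(a,c)$ have a unique analytic solution $c=c(a)$ near the identity of $G^{n+s}$. This defines a homomorphism from $\Pi$ to the group of germs of analytic maps $(G^n,1)\to(G,1)$. That group is residually nilpotent, because a $k$-fold commutator of germs is $1+O(|a-1|^k)$. So the homomorphism factors through $\Gamma$. The real algebraic set $\Hom(\Gamma,G)\subseteq G^{n+s}$ is cut out by finitely many relations of $\Gamma$. It therefore agrees with the graph of $c(a)$ near the trivial representation.

Let $X\subseteq\Hom(\Gamma,G)$ be the Zariski closure of the part of this graph in a small round ball. A semialgebraic set has the same dimension as its Zariski closure \cite[Section 2.8]{BCR}, so $X$ is a compact real algebraic set of dimension $3n$. The sum of the top-dimensional simplices in a semialgebraic triangulation of such a set is a mod $2$ cycle \cite[Section 11.3]{BCR}. Denote its class by $[X]$. We claim that the restriction map $f\colon X\to G^n$ has degree one mod $2$ on $[X]$. This implies that $f$ is onto.

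Conjugation by the quaternion $i$ defines an involution $\iota$ of $X$ and of $G^n$, and $f$ is equivariant. A fixed point in $X$ is a representation into the circle group through $i$, so it is determined by its values on $a_1,\dots,a_n$. In particular, the fixed set has dimension at most $n$. Triangulate $X/\iota$ with the fixed set as a subcomplex, and lift a subdivision to $X$. The top-dimensional simplices are exchanged in pairs, so the quotient map $q\colon X\to X/\iota$ satisfies $q_*[X]=0$.

Write $f^{-1}(1)=\{1\}\sqcup Z$. The trivial representation is isolated in this fiber and contributes one to the degree. The compact set $Z$ contains no fixed point. Use the exponential map to identify an invariant neighborhood of $1\in G^n$ with a ball in the Lie algebra $\mathfrak g^n$. Choose an invariant open neighborhood $O\subseteq X$ of $Z$ which has no fixed points and maps into this ball. Then $f|_O$ descends to a section of the vector bundle $(O\times\mathfrak g^n)/\iota\to O/\iota$, with zero set $Z/\iota$. Pulling back the mod $2$ Thom class and applying excision gives
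\[
e\in H^{3n}\bigl(X/\iota,(X\setminus Z)/\iota;\F_2\bigr).
\]
The contribution of $Z$ to the degree is $\langle q^*e,[X]\rangle=\langle e,q_*[X]\rangle=0$. This proves the claim.
\end{proof}

\begin{corollary}\label{cor:tool}
Let $a_1,\dots,a_n$ be as in Proposition~\ref{prop:extension}, and suppose that the meridians of $U$ are equal in $\Gamma(\Delta)$ to words $r_1,\dots,r_n$ in the $a_i$. Then every homomorphism $\langle a_1,\dots,a_n\mid r_1,\dots,r_n\rangle\to\SU$ is trivial.
\end{corollary}

\begin{proof}
Extend the values on the $a_i$ to a representation of $\Gamma(\Delta)$. The extension kills the meridians. These normally generate $\pi$, because $B^4$ is simply connected.
\end{proof}

\begin{remark}
Propositions~\ref{prop:linking} and~\ref{prop:extension} hold in any integral homology ball. The proof of Corollary~\ref{cor:tool} is the only place where the obstruction uses simple connectivity.
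\end{remark}

\section{Proofs of Theorems~\ref{thm:uncomputable}, \ref{thm:homologyball}, and \ref{thm:main}}\label{sect:proof}

We first turn a system of equations over a free group into a link. Let $U_0$ be an unlink with meridians $x_1,\dots,x_m$. Let $C$ be an oriented $4$-manifold obtained from $S^3\times[0,1]$ by attaching $q\geq1$ $1$-handles and some $2$-handles to the upper boundary, away from $U_0\times\{1\}$. We assume that each attaching circle passes over at least one $1$-handle. Choose paths in $E(U_0)$ from the base point to the feet of the $1$-handles. Each attaching circle then spells a cyclic word
\begin{equation}\label{eq:word}
\xi_{j_1}^{\epsilon_1}w_1\,\xi_{j_2}^{\epsilon_2}w_2\cdots\xi_{j_l}^{\epsilon_l}w_l ,
\end{equation}
where $\xi_j$ records a passage over the $j$th $1$-handle, $\epsilon_k=\pm1$, and $w_k$ is a word in the $x_i$. Setting these words equal to $1$ gives the \emph{equations of $C$}, in the unknowns $\xi_1,\dots,\xi_q$.

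\begin{proposition}\label{prop:link}
From a diagram of $(C,U_0)$ and an integer $d\ge0$, one can compute a link $L$ and an integer $g$ with the following properties.
\begin{enumerate}
\item Suppose that $C$ lies in a smooth integral homology ball $V$ with $\partial V=S^3\times\{0\}$, and that $U_0$ bounds disjoint smooth disks in $V$ which meet $C$ in $U_0\times[0,1]$. Then the components of $L$ bound disjoint smooth oriented surfaces of total genus $g$ in $V$.
\item If $\gtop(L)\le g+d$, then the equations of $C$ have a solution in $\Gamma(\Delta_0)$ for some locally flat slice disks $\Delta_0\subseteq B^4$ for $U_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $K\ge4$ be an upper bound for the lengths $l$ in \eqref{eq:word}, and put
\[
S=2q+K+1,\quad R=qS,\quad M=K(R+1)+d+1,\quad N=MR+R+d+2 .
\]

\smallskip\noindent\emph{Step 1: Surfaces in $C$.}
Write each $1$-handle as $B^3\times[0,1]$, and choose an $S$-component unlink in $B^3$. We call its components \emph{rings}, so there are $R$ rings in all. A ring $T$ gives an annulus $T\times[0,1]$. Denote its boundary circles in the initial and terminal feet by $T^-$ and $T^+$.

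A \emph{type} consists of a word together with a list of rings. The word is either one of the words \eqref{eq:word}, or one of the words $\xi_j\xi_j^{-1}$, regarded as having length two. The list consists of distinct rings $T_1,\dots,T_l$, with $T_k$ in the $j_k$th handle. For each type we build $N$ planar surfaces, called \emph{plates}.

For a word \eqref{eq:word}, begin with two adjacent parallel copies of the core of the $2$-handle. At the $k$th passage over a $1$-handle, their boundaries run along $\{\text{two points}\}\times[0,1]\subseteq\partial B^3\times[0,1]$. Join the two points by a proper arc in $B^3$. We choose this arc so that, when closed up in $\partial B^3$, it has linking number $\pm1$ with $T_k$ and zero with the other rings. Its product with $[0,1]$ is a band joining the two cores. The two cores and the $l$ bands form a sphere with $l$ holes. Its boundary circles $e_1,\dots,e_l=e_0$ lie in $S^3\times\{1\}$, and $e_k$ runs along the part $w_k$ of the attaching circle and back.

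For the word $\xi_j\xi_j^{-1}$, choose a circle in $B^3$ having linking number $\pm1$ with each of $T_1$ and $T_2$, and zero with the other rings. The plate is its product with $[0,1]$. Let $e_0=e_2$ and $e_1$ be its initial and terminal boundary circles.

We use different parallel cores for different plates, and take all arcs and circles in each $B^3$ to be disjoint. Extend all of these surfaces vertically through $S^3\times[0,1]$ and smooth the corners. They are disjoint from each other and from $U_0\times[0,1]$. Each boundary circle is null-homotopic in $E(U_0)$.

\smallskip\noindent\emph{Step 2: The link.}
Enlarge $U_0$ to an unlink $U$ by adding small split unknots. We add one with meridian $\zeta_T$ for each ring $T$, and $l-1$ with meridians $z_{p,1},\dots,z_{p,l-1}$ for each plate $p$ of length $l=l_p$. Put $z_{p,0}=z_{p,l}=1$.

The chosen paths determine preferred lifts of the feet, and hence of the circles $T^\pm$, to the universal cover of $E(U)$. For a plate, let $\widetilde e_k$ be the lift of $e_k$ whose end at the $(k+1)$st passage lies in a preferred lift of a foot. Its end at the $k$th passage then lies in $w_k^{-1}$ times a preferred lift.

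For each ring, join $T^-$ to $T^+$ by a band in $E(U)$, and call the resulting knot $T$. For each plate, join $e_0$ to each of $e_1,\dots,e_{l-1}$ by a band, and call the resulting knot $p$. The bands are disjoint and respect the boundary orientations. Their homotopy classes are chosen so that $T$ lifts to a band sum of $\widetilde T^-$ and $\zeta_T\widetilde T^+$, and $p$ lifts to a band sum of the circles $z_{p,k}\widetilde e_k$ for $0\leq k<l$. We use these lifts to define $\lambda$.

The rings of a plate $p$ are distinct, so only its $k$th passage contributes to $\lambda(p,T_k)$. It contributes once at each foot, with opposite signs. Thus
\begin{equation}\label{eq:lambda}
\lambda(p,T_k)=\pm
\begin{cases}
z_{p,k-1}-z_{p,k}\,w_k^{-1}\zeta_{T_k}^{-1}&\text{if }\epsilon_k=1,\\[2pt]
z_{p,k-1}\,\zeta_{T_k}^{-1}-z_{p,k}\,w_k^{-1}&\text{if }\epsilon_k=-1.
\end{cases}
\end{equation}

Let $L'$ be the union of $U$ and all the knots $T$ and $p$. Put
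\[
g=MR+\sum_p(l_p-1).
\]
Form $L$ from $L'$ by replacing each $T$ with $M$ untwisted parallel copies, and each component of $U$ with $g+d+1$ untwisted parallel copies. All of these operations can be carried out on the diagram.

Under the hypothesis of (1), the components of $U$ bound disks disjoint from the surfaces of Step 1. Adding the bands in a collar of $\partial V$ gives a surface of genus one for each $T$ and a surface of genus $l_p-1$ for each $p$. In a homology ball, the zero framing of a knot extends over any oriented surface that it bounds. Taking parallel copies proves (1).

\smallskip\noindent\emph{Step 3: Most plates have the expected genus.}
Now suppose that $L$ bounds locally flat surfaces of total genus at most $g+d$ in $B^4$. From each family of parallel components, keep one whose surface has least genus. The resulting sublink is isotopic to $L'$, and $U$ bounds disks $\Delta$. Let $g_T$ and $g_p$ be the genera of the other surfaces, and put $\gamma=\sum_Tg_T$. Then
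\begin{equation}\label{eq:budget}
M\gamma+\sum_pg_p\le g+d.
\end{equation}
We use the notation of Section~\ref{sect:tool} for these disks. The classes of the meridians $x_i$, $\zeta_T$, and $z_{p,k}$ form a basis of $\HH$. Let $\HH_T$ and $\HH_p$ be the subspaces spanned by $H_T$ and $H_p$. By Proposition~\ref{prop:linking}(1), their dimensions are at most $g_T$ and $g_p$.

Fix a plate $p$. By \eqref{eq:lambda} and Proposition~\ref{prop:linking}(2), there are $v_k\in\overline H_{T_k}$, possibly depending on $p$, such that
\begin{equation}\label{eq:h}
z_{p,k-1}\,(v_k\zeta_{T_k})^{\epsilon_k}\,w_k\,z_{p,k}^{-1}\in\overline H_p
\qquad(1\le k\le l).
\end{equation}
Multiplying these elements gives
\begin{equation}\label{eq:c}
c_p:=(v_1\zeta_{T_1})^{\epsilon_1}w_1\cdots(v_l\zeta_{T_l})^{\epsilon_l}w_l\in\overline H_p .
\end{equation}
The same proposition provides elements $v'_k$ of the discrete groups $H_{T_k}$ for which \eqref{eq:h} and \eqref{eq:c} hold after passing to homology.

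Let $\mathcal B\subseteq\HH$ be spanned by all the $[x_i]$, $[\zeta_T]$, and $\HH_T$. After discarding at most $\gamma$ of the basis vectors $[z_{p,k}]$, the remaining ones are linearly independent modulo $\mathcal B$. Call a plate \emph{exceptional} if one of its vectors was discarded. By \eqref{eq:h}, the image of $\HH_p$ in $\HH/\mathcal B$ contains each $[z_{p,k}]$. So $g_p\ge l_p-1$ unless $p$ is exceptional.

Call $p$ \emph{good} if it is not exceptional and $g_p=l_p-1$. Let $b$ be the number of plates that are neither good nor exceptional. Then $\sum g_p\ge\sum(l_p-1)-K\gamma+b$, and \eqref{eq:budget} gives
\[
(M-K)\gamma+b\le MR+d .
\]
Since $(M-K)(R+1)=MR+d+1$, we obtain $\gamma\le R$ and $b\le MR+d$. At most $N-2$ plates fail to be good. Hence every type has at least two good plates.

For a good plate, a dimension count shows that $\HH_p\cap\mathcal B=0$. The class $[c_p]$ lies in this intersection, so
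\begin{equation}\label{eq:abelian}
\sum_{k=1}^l\Bigl(\epsilon_k\bigl([v_k]+[\zeta_{T_k}]\bigr)+[w_k]\Bigr)=0 .
\end{equation}
The same equation holds with $v_k'$ in place of $v_k$. If $p$ and $p'$ are distinct good plates, then $\HH_p+\HH_{p'}$ has dimension $g_p+g_{p'}$. By Proposition~\ref{prop:linking}(1) and (F1), the groups $\overline H_p$ and $\overline H_{p'}$ are generated by disjoint parts of a free basis of a free pro-$2$ group. Consequently
\begin{equation}\label{eq:disjoint}
\overline H_p\cap\overline H_{p'}=1 .
\end{equation}

\smallskip\noindent\emph{Step 4: The solution.}
For a ring $T$, consider the affine subspace $\Lambda_T=[\zeta_T]+\HH_T$. Applying \eqref{eq:abelian} to the word $\xi_j\xi_j^{-1}$ shows that $\Lambda_T$ meets $\Lambda_{T'}$ whenever $T$ and $T'$ belong to the same handle. In particular, each handle has at most one ring with $g_T=0$. Since $\sum g_T\le R$, at most $q$ rings have $g_T\ge2$. Each handle therefore has at least $S-q-1=q+K$ rings with $g_T=1$.

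For these rings in the $j$th handle, the sets $\Lambda_T$ are points or lines, and any two meet. They do not lie in one affine plane, because they contain at least four affinely independent points $[\zeta_T]$. Lines that meet pairwise are either coplanar or concurrent. It follows that these $\Lambda_T$ have a common point $\eta_j$.

Let $\mathcal E$ be the span of the $[x_i]$ and $\eta_1,\dots,\eta_q$. Discard at most $q$ of the rings with $g_T=1$, so that the classes $[\zeta_T]$ of the remaining ones are linearly independent modulo $\mathcal E$. Call the remaining rings with $g_T=1$ \emph{good}. Every handle has at least $K$ good rings. For a good ring $T$ in the $j$th handle, $\Lambda_T$ is the line through the distinct points $[\zeta_T]$ and $\eta_j$.

Let $p$ be a good plate all of whose rings are good. There are $s_k\in\Q_2$ with
\[
[v_k]+[\zeta_{T_k}]=\eta_{j_k}+s_k\bigl([\zeta_{T_k}]-\eta_{j_k}\bigr).
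\]
Reducing \eqref{eq:abelian} modulo $\mathcal E$ shows that every $s_k$ is zero. The same argument applies to $v_k'$, so
\[
[v_k]=[v_k']=\eta_{j_k}-[\zeta_{T_k}]\ne0 .
\]
The group $\overline H_{T_k}$ is procyclic, and by (F2) it injects into $\HH$. Thus $v_k$ is the image of $v'_k$, and so belongs to $\Gamma(\Delta)$. It also depends only on $T_k$, and not on $p$. We may therefore write $\xi_{T_k}=v_k\zeta_{T_k}\in\Gamma(\Delta)$.

Consider any type with good rings, and two good plates $p,p'$ of that type. We have just shown that $c_p=c_{p'}$. By \eqref{eq:disjoint}, this element is trivial. For the words $\xi_j\xi_j^{-1}$, this says that $\xi_T$ takes the same value on all good rings in the $j$th handle. Assign this value to $\xi_j$. Each word \eqref{eq:word} occurs in a type with good rings, so the assignment solves the equations of $C$. Finally, let $\Delta_0\subseteq\Delta$ consist of the disks bounded by $U_0$. The inclusion $E(\Delta)\subseteq E(\Delta_0)$ carries our solution to a solution in $\Gamma(\Delta_0)$.
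\end{proof}

Next we encode polynomial equations in a family of balanced presentations. A presentation is \emph{AC-trivial} if its relators can be changed into its generators by inverting relators, conjugating relators, and multiplying one relator by another. These moves allow a relator to be replaced by any word that agrees with it modulo the other relators.

\begin{proposition}\label{prop:presentation}
From a finite system $\mathcal S$ of integer polynomial equations, one can compute words $r_1,\dots,r_m$ in letters $a_1,b_1,\dots,a_m,b_m$ with the properties below. For $\mathbf n\in\Z^m$, let $P(\mathbf n)$ be the presentation with generators $a_1,\dots,a_m$ whose relators are obtained from the $r_j$ by substituting $b_i=a_i^{n_i}$.
\begin{enumerate}
\item The word $r_j$ has exponent sum $-1$ in $a_j$. It has exponent sum zero in $b_j$, and in $a_i$ and $b_i$ for all $i>j$.
\item If $\mathcal S$ has an integer solution, then some $P(\mathbf n)$ is AC-trivial.
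\item If $\mathcal S$ has no integer solution, then the group of every $P(\mathbf n)$ has a nontrivial homomorphism to $\SU$.
\end{enumerate}
\end{proposition}

\begin{proof}
After introducing extra unknowns, we may assume that $\mathcal S$ consists of equations of the forms $t_i=1$, $t_i+t_j=t_k$, and $t_it_j=t_k$. We give the generators individual names. For a generator $a$, we write $\hat a$ for the corresponding letter $b$ and $n_a$ for its exponent. An equation $a=w$ stands for the relator $a^{-1}w$.

The first generator is $y$, and its relator is given below. The second is $s$, with $s=ysys^{-1}y^{-1}$. This is the braid relation, so it implies that the word $h=(ys)^3$ commutes with $y$. For each unknown $t_i$, add a generator $c_i$ with $c_i=y$. For each equation $t_it_j=t_k$, add three new generators $o,e,f$ with
\[
o=h,\qquad e=yh,\qquad f=\hat c_ih .
\]
Associate \emph{test words} to the equations as follows:
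\[
\begin{array}{lcl}
t_i=1&:&\hat c_i\,y^{-1},\\[2pt]
t_i+t_j=t_k&:&\hat c_i\,\hat c_j\,\hat c_k^{-1},\\[2pt]
t_it_j=t_k&:&\hat e^{-1}\hat c_j\,\hat o\quad\text{and}\quad\hat f^{-1}\hat c_k\,\hat o .
\end{array}
\]
For each test word $\theta$, add generators $u=u_\theta$ and $v=v_\theta$, in this order, with the braid relations $u=yuyu^{-1}y^{-1}$ and $v=uvuv^{-1}u^{-1}$. The relation for $y$ is
\begin{equation}\label{eq:closing}
y=\prod_\theta\,[\theta^2,\,u_\theta v_\theta u_\theta],
\end{equation}
where $[\alpha,\beta]=\alpha\beta\alpha^{-1}\beta^{-1}$. Property (1) is immediate.

Fix $\mathbf n$ and put $t_i=n_{c_i}$. Modulo the relations other than \eqref{eq:closing}, each test word takes the form $y^\alpha h^\beta$. For the four kinds of test word above, the pairs $(\alpha,\beta)$ are
\[
(t_i-1,\,0),\quad(t_i+t_j-t_k,\,0),\quad(t_j-n_e,\,n_o-n_e),\quad(t_k-t_in_f,\,n_o-n_f).
\]
Hence $\mathcal S$ has an integer solution if and only if all of these pairs vanish for some $\mathbf n$.

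Suppose that they all vanish. Then we may replace the relator \eqref{eq:closing} by $y$. For every other generator $a$, the right side of its relation becomes freely trivial when the preceding generators are deleted. Proceeding in order, we replace its relator by $a$. This proves (2).

For (3), we need a calculation in $\SU$. Let $\phi\in[\pi/3,2\pi/3]$, and let $u=\cos\phi+\mathbf u\sin\phi$ and $v=\cos\phi+\mathbf v\sin\phi$, where $\mathbf u$ and $\mathbf v$ are unit pure quaternions. Suppose that the angle $\psi$ between these axes satisfies
\[
\cos\psi=\frac1{2\sin^2\phi}-1,\qquad\text{so that}\quad\frac\pi2<\psi\le\frac{2\pi}3 .
\]
Then $\operatorname{Re}(uv)=1/2$, and $\operatorname{Re}(uvu)=2\cos\phi\operatorname{Re}(uv)-\operatorname{Re}(v)=0$. Thus $(uv)^3=-1=(uvu)^2$, which gives $uvu=vuv$. The quaternion $uvu$ is pure. Its angle $\chi$ with $\mathbf u$ satisfies $\sin\phi\cos\chi=\operatorname{Re}(uvu\cdot u^{-1})=1/2$, so $\pi/4<\chi\le\pi/3$.

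Now suppose that some test word $\theta$ has $(\alpha,\beta)\ne(0,0)$. Send $y$ to $\cos\phi+i\sin\phi$, with $\phi\in[\pi/3,2\pi/3]$ to be chosen. If $\alpha\ne0$, send $s$ to a conjugate of $y$ whose axis makes the angle $\psi$ with $i$. Then $h=-1$ and $\theta^2=y^{2\alpha}$. If $\alpha=0$, send $s$ to $y$, so that $\theta^2=y^{12\beta}$. In either case $\theta^2=y^{2\nu}$ for an integer $\nu\ne0$ that does not depend on $\phi$. The images of the generators $c_i,o,e,f$ are determined by their relations.

For every other test word $\theta'$, send $u_{\theta'}$ and $v_{\theta'}$ to $y$. Its commutator in \eqref{eq:closing} is then trivial. Send $u=u_\theta$ and $v=v_\theta$ to conjugates of $y$ such that $\mathbf u$ makes the angle $\psi$ with both $i$ and $\mathbf v$. As $\mathbf v$ rotates about $\mathbf u$, the angle between $uvu$ and $i$ takes every value from $\psi-\chi$ to $\psi+\chi$. We may therefore make it $\pi/2$. Conjugation by $uvu$ then inverts $y$, and \eqref{eq:closing} becomes $y=y^{4\nu}$. The integer $D=|4\nu-1|$ is odd and at least $3$, so there is an integer $\kappa$ in $[D/6,D/3]$. Taking $\phi=2\pi\kappa/D$ gives a nontrivial representation.
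\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the words $r_1,\dots,r_m$ of Proposition~\ref{prop:presentation}, and let $U_0$ be an unlink with meridians $x_1,\dots,x_m$. Form the boundary connected sum of $S^3\times[0,1]$, along its upper boundary, with $m$ copies of $T^2\times[0,1]^2$. The $j$th copy consists of $1$-handles $a_j$ and $b_j$ and a $2$-handle attached along their commutator. Attach $m$ more $2$-handles, with any framings, along curves spelling $r_jx_j^{-1}$. We make all of these attachments away from $U_0\times\{1\}$ and from the faces $T^2\times\{1\}\times[0,1]$. Call the result $C$. Its equations are
\begin{equation}\label{eq:system}
[a_j,b_j]=1,\qquad r_j(a,b)=x_j\qquad(1\le j\le m).
\end{equation}
Let $L$ and $g$ be given by Proposition~\ref{prop:link}. They are computed from $\mathcal S$ and $d$ alone.

For $\mathbf n\in\Z^m$, glue a copy of $(S^1\times D^2)\times[0,1]$ to each face $T^2\times\{1\}\times[0,1]$, so that the $j$th solid torus has meridian $b_ja_j^{-n_j}$. Call the result $C(\mathbf n)$. This gluing turns the $j$th copy of $T^2\times[0,1]^2$ into a copy of $S^1\times B^3$, whose fundamental group is generated by $a_j$ and in which $b_j=a_j^{n_j}$. Capping the lower boundary therefore gives a $2$-handlebody
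\[
Y(\mathbf n)=B^4\cup C(\mathbf n)
\]
with presentation $P(\mathbf n)$. It is acyclic by Proposition~\ref{prop:presentation}(1). Let $V(\mathbf n)=C(\mathbf n)\cup-Y(\mathbf n)$ be its double with the interior of one of the two capping balls removed. This is a smooth integral homology ball which contains $C$ and has boundary $S^3\times\{0\}$. The annuli $U_0\times[0,1]$, their mirror images, and the standard disks in the remaining capping ball form slice disks for $U_0$. Proposition~\ref{prop:link}(1) shows that $L$ bounds surfaces of total genus $g$ in every $V(\mathbf n)$. This proves (1).

If $\mathcal S$ has an integer solution, choose $\mathbf n$ so that $P(\mathbf n)$ is AC-trivial. We apply the argument of Andrews and Curtis \cite{AC}; see also \cite[Section 5.1]{GS}. The $5$-manifold $Y(\mathbf n)\times[0,1]$ is a $2$-handlebody with the same presentation. Homotopic circles in a $4$-manifold are isotopic. So the moves on the relators are realized by handle slides and isotopies, after which the $2$-handles cancel the $1$-handles, whatever their framings. Hence $Y(\mathbf n)\times[0,1]$ is diffeomorphic to $B^5$. Its boundary is the double of $Y(\mathbf n)$, so $V(\mathbf n)$ is diffeomorphic to $B^4$. This proves (2).

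Finally, suppose that $\gtop(L)\le g+d$. By Proposition~\ref{prop:link}(2), the system \eqref{eq:system} has a solution in $\Gamma(\Delta_0)$ for some slice disks $\Delta_0\subseteq B^4$. We claim that for each $j$,
\[
[a_j]\in-[x_j]+\Z\langle[x_1],\dots,[x_{j-1}]\rangle
\quad\text{and}\quad
b_j=a_j^{n_j}\ \text{ for some }n_j\in\Z .
\]
Assume this for smaller indices. The first assertion follows from Proposition~\ref{prop:presentation}(1) by abelianizing $r_j(a,b)=x_j$. In particular, $[a_j]$ is a primitive integral class. By (F2), the commuting elements $a_j$ and $b_j$ lie in a procyclic group which injects into homology. The integral class $[b_j]$ is thus proportional to $[a_j]$, so it equals $n_j[a_j]$ for some $n_j\in\Z$. Injectivity gives $b_j=a_j^{n_j}$, and the claim follows.

The classes $[a_j]$ now form a basis of $H_1(E(\Delta_0);\Z)$, and the meridians $x_j$ are the relators of $P(\mathbf n)$. By Corollary~\ref{cor:tool}, the group of $P(\mathbf n)$ has no nontrivial homomorphism to $\SU$. By Proposition~\ref{prop:presentation}(3), $\mathcal S$ has an integer solution. This proves (3).
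\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uncomputable}]
Suppose that an algorithm always returns an integer within $e\in\Z_{\geq0}$ of $g_4(L)$. Given $\mathcal S$, apply Theorem~\ref{thm:main} with $d=2e$. The resulting link has vanishing pairwise linking numbers, by part (1). If $\mathcal S$ has an integer solution, the algorithm returns at most $g+e$. Otherwise $g_4(L)\ge\gtop(L)>g+2e$, and it returns more than $g+e$. We could therefore decide whether a polynomial equation has an integer solution, contrary to Matiyasevich's theorem \cite{Matiyasevich}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homologyball}]
Apply parts (1) and (3) of Theorem~\ref{thm:main} to the inconsistent system $t_1=1$, $t_1+t_1=t_1$.
\end{proof}

\begin{thebibliography}{dMRST21}

\bibitem[AC65]{AC}
J.~J. Andrews and M.~L. Curtis, \emph{Free groups and handlebodies}, Proc. Amer. Math. Soc. \textbf{16} (1965), 192--195.

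\bibitem[BCR98]{BCR}
J.~Bochnak, M.~Coste, and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[Cha08]{Cha}
J.~C. Cha, \emph{Injectivity theorems and algebraic closures of groups with coefficients}, Proc. Lond. Math. Soc. \textbf{96} (2008), 227--250.

\bibitem[CFT09]{CFT}
T.~D. Cochran, S.~Friedl, and P.~Teichner, \emph{New constructions of slice links}, Comment. Math. Helv. \textbf{84} (2009), 617--638.

\bibitem[CO93]{CO}
T.~D. Cochran and K.~E. Orr, \emph{Not all links are concordant to boundary links}, Ann. of Math. \textbf{138} (1993), 519--554.

\bibitem[DP19]{DP}
C.~W. Davis and J.~Park, \emph{Concordance to links with an unknotted component}, arXiv:1908.02396.

\bibitem[dMRST21]{dMRST}
A.~de Mesmay, Y.~Rieck, E.~Sedgwick, and M.~Tancer, \emph{The unbearable hardness of unknotting}, Adv. Math. \textbf{381} (2021), 107648; arXiv:1810.03502.

\bibitem[FQ90]{FQ}
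M.~H. Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem[GR62]{GR}
M.~Gerstenhaber and O.~S. Rothaus, \emph{The solution of sets of equations in groups}, Proc. Nat. Acad. Sci. U.S.A. \textbf{48} (1962), 1531--1533.

\bibitem[GS99]{GS}
R.~E. Gompf and A.~I. Stipsicz, \emph{4-manifolds and Kirby calculus}, American Mathematical Society, 1999.

\bibitem[Gru57]{Gruenberg}
K.~W. Gruenberg, \emph{Residual properties of infinite soluble groups}, Proc. London Math. Soc. \textbf{7} (1957), 29--62.

\bibitem[HLP99]{HLP}
J.~Hass, J.~C. Lagarias, and N.~Pippenger, \emph{The computational complexity of knot and link problems}, J. ACM \textbf{46} (1999), 185--211.

\bibitem[IIKM26]{IIKM}
V.~Ionin, S.~O. Ivanov, A.~Kuzminskiy, and R.~Mikhailov, \emph{Pronilpotent completions of groups and concordance theory}, arXiv:2612.34007.

\bibitem[Lev89]{Levine89}
J.~P. Levine, \emph{Link concordance and algebraic closure of groups}, Comment. Math. Helv. \textbf{64} (1989), 236--255.

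\bibitem[Lev94]{Levine94}
J.~P. Levine, \emph{Link invariants via the eta invariant}, Comment. Math. Helv. \textbf{69} (1994), 82--119.

\bibitem[Man26]{Manolescu}
C.~Manolescu, \emph{From knots to four-manifolds}, arXiv:2601.05425.

\bibitem[Mar58]{Markov}
A.~A. Markov, \emph{The insolubility of the problem of homeomorphy}, Dokl. Akad. Nauk SSSR \textbf{121} (1958), 218--220.

\bibitem[Mat70]{Matiyasevich}
Yu.~V. Matiyasevich, \emph{The Diophantineness of enumerable sets}, Dokl. Akad. Nauk SSSR \textbf{191} (1970), 279--282.

\bibitem[Ser97]{Serre}
J.-P. Serre, \emph{Galois cohomology}, Springer, 1997.

\bibitem[Sta65]{Stallings}
J.~Stallings, \emph{Homology and central series of groups}, J. Algebra \textbf{2} (1965), 170--181.

\bibitem[Und26]{TwoRelator}
\emph{Undecidability in two-relator presentations and four-manifolds}, preprint, arXiv:2612.23192.

\end{thebibliography}
\end{document}
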